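\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\OO{\mathbb O}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}
\newcommand\ft{\mathfrak t}
\newcommand\fz{\mathfrak z}
\newcommand\fX{\mathfrak X}
\newcommand\hG{\widehat G}
\newcommand\hT{\widehat T}
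\newcommand\hX{\widehat X}
\newcommand\tW{\tilde W}
\newcommand\tw{\tilde w}
\newcommand\vp{\varpi}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IC{\mathrm{IC}}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title{Affine Lusztig varieties and Langlands duality for conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To every conjugacy class $X$ of a simply connected complex semisimple group, we attach a local system on finitely many conjugacy classes of the same dimension in the Langlands dual group.
We prove that its sections count the components of critical dimension of the affine Lusztig varieties of $X$.
For this, we express orbital integrals of spherical functions through the Hodge filtration of Springer sheaves on the dual group.
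\end{abstract}

\section{Introduction}

Let $G$ be a split simply connected semisimple group over $\Z$, with a split maximal torus $T$ and a Borel subgroup $B\supset T$.
Let $r$ be its rank, $N$ the number of positive roots, and $\rho$ their half-sum.
Put $\Lambda=X_*(T)$, and let $\tW=\Lambda\rtimes W_0$ be the affine Weyl group.
Let $\hG\supset\hT$ be the complex dual groups.
A dominant $\mu\in\Lambda$ determines an irreducible representation $V_\mu$ of $\hG$.

Let $F=\F_q((\vp))$, where the characteristic is sufficiently large.
Let $K=G(\F_q[[\vp]])$, with $\vol K=1$, and let $I\subset K$ be the Iwahori subgroup given by $B$.
We use the same letters over other residue fields.
Let $f_\mu$ be the spherical function whose Satake transform is the character of $V_\mu$.
A proper subset $J$ of the affine simple reflections gives a finite group $W_J$ and a parahoric subgroup $P_J=\overline P_J\ltimes P_J^+$.
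For a finite-dimensional representation $E$ of $\tW$, put
$$
Q^J_E=\frac1{\sharp W_J}\sum_{v\in W_J}\tr(v,E)\,Q_v,
$$
where the $Q_v$ are the Green functions of $\overline P_J(\F_q)$.

The representation $E$ also has a meaning for $\hG$.
If $E$ is irreducible, Springer theory attaches to it a Hodge module $\cK_E$ on the closure of a conjugacy class of $\hG$ (cf.\ \S\ref{dual}).
Using the Hodge filtration, we put
$$
h_{E,\mu}(t)=\sum_{i\ge0}t^i\dim\Hom_{\hG}\bigl(V_\mu,\Gamma(\hG,\gr_i\cK_E)\bigr),
$$
and we extend this additively to all $E$.
Our first result says that the Satake transform exchanges these two uses of $E$.

\begin{theo}[Theorem \ref{formula}]\label{intro-formula}
There is a unique linear combination $D_E$ of unipotent orbital integrals on $G(F)$ such that $D_E(1_{eP_J^+})=q^r\vol(P_J^+)Q^J_E(e)$ for all $J$ and all unipotent $e\in\overline P_J(\F_q)$.
For every dominant $\mu$, we have
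$$
D_E(f_\mu)=h_{E,\mu}(q^{-1}).
$$
\end{theo}

For the sign character, this is Lusztig's identity between $f_\mu(1)$ and the generalized exponents of $V_\mu$ \cite{Lus83}.
In \S\ref{sec-formula} we also allow a semisimple part.
The proof applies the localization method of Goresky--Kottwitz--MacPherson \cite{GKM} to affine Lusztig varieties, and compares the result with Ginzburg's description of the Harish-Chandra module \cite{Gin12}.

Our main application concerns the affine Lusztig varieties
$$
Y_\mu(\gamma)=\{gK\in G(L)/K\mid g^{-1}\gamma g\in K\vp^\mu K\},\qquad L=\C((\vp)),
$$
introduced by Kottwitz and Viehmann \cite{KV}.
For regular semisimple $\gamma$, Chi \cite{Chi} conjectured that the centralizer orbits of top-dimensional components are counted by a weight multiplicity of $V_\mu$.
After work of Chi and of He \cite{He25}, this was proved by Shimada \cite{Shi}.
We determine what replaces the weight multiplicity when $\gamma$ is singular or unipotent.

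Let $X$ be any conjugacy class of $G(\C)$, and put $X_\mu=X(L)\cap K\vp^\mu K$.
The set of $K$-orbits on $X_\mu$ is $\bigsqcup_\gamma Z_G(\gamma)(L)\backslash Y_\mu(\gamma)$, where $\gamma$ runs over the finitely many $G(L)$-classes in $X(L)$.
Although $Y_\mu(\gamma)$ may have infinite dimension, the invariant volume form of $X$ gives $X_\mu$ a finite dimension.
Let $n_X(\mu)$ be the number of components of $X_\mu$ of the {\it critical dimension} $\langle\mu,\rho\rangle$.
The definitions are in \S\ref{critical}.

\begin{theo}[Theorem \ref{main}]\label{intro-main}
Let $X$ be a conjugacy class of $G(\C)$.
There are a finite union $\hX$ of conjugacy classes of $\hG$, all of dimension $\dim X$, and a $\hG$-equivariant local system $\cL$ on $\hX$ with the following property.
For every dominant $\mu$, we have $\dim X_\mu\le\langle\mu,\rho\rangle$ and
$$
n_X(\mu)=\dim\Hom_{\hG}\bigl(V_\mu,\Gamma(\hX,\cL)\bigr).
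$$
\end{theo}

Here $\Gamma$ denotes the algebraic sections of the vector bundle of $\cL$.
The pair $(\hX,\cL)$ is constructed in \S\ref{construction} from a multiplicity-free primitive ideal, whose existence is due to Premet \cite{Pre}.
The semisimple part of $\hX$ is the exponential of the infinitesimal character of this ideal.

For regular semisimple $X$, we recover Chi's number $\dim V_\mu(0)$.
In general, the duality does not preserve Jordan decomposition.
In type $G_2$, it exchanges the minimal unipotent class and the semisimple class $G_2/\mathrm{SL}_3$.
In type $E_8$, the minimal unipotent class is dual to itself, while the unipotent class $4A_1$ is dual to a class of involutions (cf.\ Remark \ref{examples}).

A dimension-preserving duality between rigid conjugacy classes of $G$ and $\hG$ was predicted by Gukov and Witten \cite{GW}.
The passage between the two groups through Weyl group representations goes back to Lusztig (cf.\ \cite{Lus15}).
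Assem \cite{Ass} computed unipotent orbital integrals of spherical functions for certain classes of symplectic groups.
Theorem \ref{intro-main} treats classes defined over $\C$, so it complements \cite{Shi} and does not contain it.
If $n_X(\mu)=0$, it does not count the components of smaller dimension.

\section{Proof of Theorem \ref{intro-formula}}\label{sec-formula}

Put $\ft=\Lambda\otimes\C$, $S=\C[\ft]$ and $R=\C[\Lambda]\otimes S=\C[T^*\hT]$.
We grade $R$ by the degree in $S$.
For a root $\alpha$, let $\fm_\alpha\subset R$ be the ideal $(\alpha,1-e^{\alpha^\vee})$.
Fix $\mu$, and let $V^0$ be the zero weight space of $V_\mu^*$.
Write $V^0=\bigoplus_jV^0_{\alpha,j}$, where $V^0_{\alpha,j}$ comes from the summands of dimension $2j+1$ under the $\mathfrak{sl}_2$ attached to $\alpha^\vee$.
The reflection $s_\alpha$ acts on $V^0_{\alpha,j}$ by $(-1)^j$.
We will express both sides of Theorem \ref{intro-formula} through the graded $\tW$-module
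$$
C=\bigoplus_{i\ge0}C_i=\bigcap_\alpha\ \bigoplus_jV^0_{\alpha,j}\otimes\fm_\alpha^j\ \subset\ V^0\otimes R.
$$
It is the intersection of its localizations at the height one primes of $S$.
At $(\alpha)$ only the condition for $\pm\alpha$ survives, and at the other such primes there is no condition.

\subsection{Springer sheaves on the dual group}\label{dual}

Embed $T^*\hT$ diagonally in $T^*\hG\times T^*\hT$.
Let $\fX$ be the normalization of the closure of its $\hG$-saturation, where $\hG$ acts on the first factor.
The group $W_0$ acts on $\fX$ through the second factor.

\begin{lemm}\label{covariants}
Restriction to $T^*\hT$ identifies $\Hom_{\hG}(V_\mu,\C[\fX])$ with $C$.
\end{lemm}

\begin{proof}
Consider the pairs $(g,\xi)$ with $g\xi=\xi$ and $\xi$ in a fixed fiber of the coadjoint quotient.
They form a variety of dimension $\dim\hG=\dim\fX-r$, because that fiber has finitely many orbits.
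Each fiber of $\fX\to\ft$ is finite over such a variety.
Hence no divisor of $\fX$ lies over a subset of codimension two in $\ft$.
By normality, it suffices to compare the two modules at the height one primes of $S$.

Over the regular locus of $\ft$, we have $\fX=\hG/\hT\times T^*\hT$, and the claim is clear.
Near the generic point of $\alpha=0$, the variety $\fX$ is induced from the corresponding variety for the Levi subgroup with roots $\pm\alpha^\vee$.
Away from the zeros of $\fm_\alpha$, the latter is again a product.
Near a zero of $\fm_\alpha$, the exponential map reduces us to
$$
\{(p_1v,p_2v,p_1c,p_2c)\mid v\in\mathfrak{sl}_2,\ c,p_1,p_2\in\C,\ -\det v=c^2\}.
$$
This is the normal cone over the product of a quadric surface and $\mathbb P^1$.
Its functions of degree $n$ are $\bigoplus_{j\le n}\mathrm{Sym}^{2j}\C^2\otimes\C[p_1,p_2]_n$.
Thus the covariants of type $\mathrm{Sym}^{2j}\C^2$ restrict to $\fm_\alpha^j$.
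\end{proof}

Let $\pi\colon\hG\times^{\widehat B}\widehat B\to\hG\times\hT$ be the Grothendieck--Springer map, and let $\cH=\pi_+\mathcal O$ be the direct image Hodge module.
Since $\pi$ is small and birational onto its image, $\cH$ is an intersection complex and is $W_0$-equivariant.
We index the Hodge filtration so that it starts in degree $0$.
Its first step is the direct image of the canonical bundle, which is trivialized by an invariant volume form $m$.

For a reductive Lie algebra, Ginzburg \cite[Theorem 1.3.3]{Gin12} proved that the associated graded of the analogue of $\cH$ is the structure sheaf of the analogue of $\fX$.
This is a local statement.
On a transversal slice at $(\kappa,\kappa)$, with $\kappa\in\hT$, the exponential map identifies $\pi$ with a disjoint union of copies of the map for $\operatorname{Lie}Z_{\hG}(\kappa)$.
Therefore
\begin{equation}\label{ginzburg}
\Gamma(\gr\cH)=\C[\fX]\cdot m.
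\end{equation}
Each $w\in W_0$ multiplies $m$ by a unit of $\C[\Lambda]$.
We divide the action by this cocycle, so that $m$ becomes invariant.
The new action still commutes with $\cD_{\hG}$ and is semilinear over $\C[\Lambda]$.

For $\kappa\in\hT$, let $\cK_\kappa$ be the direct image on $\hG$ of the structure sheaf of the fiber of $\hG\times^{\widehat B}\widehat B$ over $\kappa$.
The source of $\pi$ is smooth over $\hT$, so the filtered relative de Rham complex computing $\cH$ commutes with derived restriction to $\kappa$.
Both direct images are concentrated in one degree by semismallness, and both are strict by \cite{Sai88}.
Hence
\begin{equation}\label{fiber}
\gr_i\cH\otimes^{\mathbf L}_{\C[\Lambda]}\C_\kappa=\gr_i\cK_\kappa .
\end{equation}
The stabilizer $W_\kappa\subset W_0$ acts on $\cK_\kappa=\cH\otimes_{\C[\Lambda]}\C_\kappa$.
On the Weyl group of $Z_{\hG}(\kappa)^\circ$, this is the Springer action for which the trivial representation belongs to the regular class.

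Every irreducible representation of $\tW$ has the form $E=\Ind_{\Lambda\rtimes W_\kappa}^{\tW}(\kappa\otimes\tau)$, where $\tau$ is an irreducible representation of $W_\kappa$.
We put $\cK_E=\Hom_{W_\kappa}(\tau,\cK_\kappa)$.
By Springer theory for $Z_{\hG}(\kappa)^\circ$, it is the intersection complex of an equivariant local system on one conjugacy class $\hX_E$ with semisimple part $\kappa$, with Tate twist $(-b_E)$.
Here $b_E=N-\frac12\dim\hX_E$.
The canonical bundle of $\hX_E$ comes from a character of the component group of the centralizer.
Let $\cL_E$ be the product of the above local system with this character.

\begin{prop}\label{hodge}
Let $E$ be irreducible.
\begin{enumerate}[(i)]
\item Each $C_i$ is projective over $\C[\Lambda]$, and $h_{E,\mu}(t)=\sum_it^i\dim\Hom_{\tW}(C_i,E)$.
\item We have $h_{E,\mu}(t)\equiv t^{b_E}\dim\Hom_{\hG}(V_\mu,\Gamma(\hX_E,\cL_E))$ modulo $t^{b_E+1}$.
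\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{covariants}, \eqref{ginzburg} and \eqref{fiber}.

For (ii), use right $\cD$-modules.
The filtration of $\cK_\kappa$ then starts in degree $-2N$, and that of $\cK_E$ starts in degree $-\dim\hX_E-b_E=-2N+b_E$.
Let $X'\to\hX_E$ be the cover given by the identity component of the centralizer.
By \cite{Sai91}, the first step of the filtration of $\cK_E$ is the corresponding isotypic part of the direct image of the canonical sheaf of a resolution of $\operatorname{Spec}\C[X']$.
This variety has rational singularities \cite[\S6]{Bro}, and the complement of $X'$ has codimension at least two.
So the sections of the first step are $\Gamma(\hX_E,\cL_E)$.
\end{proof}

\subsection{Homology of affine Lusztig varieties}

In this subsection, $\Gr$ is the affine Grassmannian over $k=\overline\F_q$, and $\sigma$ is the Frobenius map.
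We identify $\overline{\mathbb Q}_\ell$ with $\C$, so that $H^*_T(\mathrm{pt})=S$.
Let $\IC_\mu$ be the Satake sheaf of weight $0$, whose trace function is $f_\mu$.
We also view it as an equivariant complex on $\Gr\times\Gr$.

Let $\gamma\in T(k)$ be regular.
Let $\cF_\gamma$ be the pullback of $\IC_\mu$ along $y\mapsto(y,\gamma y)$.
Its support is $Y=\bigcup_{\lambda\le\mu}Y_\lambda(\gamma)$, on which $\Lambda\times T$ acts.
Put
$$
\mathsf H(\gamma)=\varinjlim_ZH^*_T\bigl(Z,\mathbb D(\cF_\gamma|_Z)\bigr),
$$
where $Z$ runs over the closed $T$-stable subvarieties of $\Gr$.

\begin{prop}\label{homology}
The $S$-module $\mathsf H(\gamma)$ is free, and $\mathsf H(\gamma)\otimes_S\C$ is the corresponding nonequivariant group.
There are isomorphisms of $R$-modules $\mathsf H(\gamma)\cong C$ that send degree $2i$ to $C_i(-i)$.
For $w\in W_0$, they turn $w\colon\mathsf H(\gamma)\to\mathsf H(w\gamma)$ into the action of $w$ on $C$.
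\end{prop}

\begin{proof}
We first show that $H^*_c(O,\cF_\gamma)$ is even for every Iwahori orbit $O=I\vp^\lambda K/K$.
Let $I^+$ be the pro-unipotent radical of $I$, and let $T^+$ be its torus part.
Consider the maps
$$
a,a'\colon I^+\to O,\qquad a(i)=i\vp^\lambda K,\quad a'(i)=i^{-1}\gamma i\gamma^{-1}\vp^\lambda K.
$$
By equivariance, $a^*\cF_\gamma\cong a'^*(\IC_\mu|_{\{\vp^\lambda\}\times O})$.
On the root spaces in the graded pieces of $I^+$, the map $i\mapsto i^{-1}\gamma i\gamma^{-1}$ is multiplication by $\alpha(\gamma)-1\ne0$.
It therefore induces an isomorphism $T^+\backslash I^+\to I^+/T^+$ modulo each Moy--Prasad subgroup.
Thus, at a finite level, $a$ and $a'$ are iterated affine space bundles of the same dimension, and
$$
H^*_c(O,\cF_\gamma)\cong H^*_c(\vp^{-\lambda}O,\IC_\mu).
$$
The set $\vp^{-\lambda}O$ is the attracting set of the base point for a generic cocharacter of $T\times\mathbb G_m^{\mathrm{rot}}$ in a suitable alcove.
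(Such hyperbolic localizations are studied in \cite{Pat}.)
Its inverse image in a Bott--Samelson resolution is a union of Bia\l ynicki-Birula cells.
Since $\langle\mu,2\rho\rangle$ is even, the decomposition theorem gives the required parity.
This proves the first assertion.

The $T$-fixed points of $\Gr$ form the set $\Lambda$, and at each of them $\cF_\gamma$ is the stalk of $\IC_\mu$ at the base point.
The weight functor of \cite{MV} maps to this stalk, and the map is an isomorphism in equivariant cohomology after inverting the roots.
By the localization theorem, we obtain an embedding
$$
\mathsf H(\gamma)\subset V^0\otimes R[\textstyle\prod_\alpha\alpha^{-1}],
$$
which becomes an equality after inverting the roots.
It gives the stated Tate twists.

Let $\alpha$ be simple, and let $M$ be the Levi subgroup with roots $\pm\alpha$.
The fixed locus of $(\ker\alpha)^\circ$ is $\Gr_M$.
After localizing at $(\alpha)$, we may replace $\Gr$ by $\Gr_M$.
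By the localization theorem on the fibers of the constant term map, we may also replace $\IC_\mu|_{\Gr_M}$ by the constant term of $\IC_\mu$.
On the neutral component, which is the only one that enters, this is the sum of the sheaves $\IC^M_{j\alpha^\vee}=\C[2j](j)$ with multiplicity spaces dual to $V^0_{\alpha,j}$.

Let $x_\alpha$ be the root subgroup of $\alpha$.
The support of the $j$-th summand of $\cF_\gamma$ is
$$
Y_j=\{\vp^\lambda x_\alpha(z)K\mid\lambda\in\Lambda,\ z\in\vp^{-j}k[[\vp]]\}.
$$
This is the unramified affine Springer fiber of $M$ with root valuation $j$.
Its equivariant homology is $\sum_{n\le j}R\,(1-e^{\alpha^\vee})^n\alpha^{-n}=\alpha^{-j}\fm_\alpha^j$, where $1$ is the class of the base point (\cite{GKM}, cf.\ \cite{Kiv}).
The zero weight space of $\IC^M_{j\alpha^\vee}$ is computed on an affine space with $j$ weights equal to $\alpha$.
So our embedding sends the classes of the base point to $V^0_{\alpha,j}\otimes\alpha^j$.

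It follows that $\mathsf H(\gamma)_{(\alpha)}=C_{(\alpha)}$.
Moreover, $s_\alpha$ fixes both the classes of the base point and $V^0_{\alpha,j}\otimes\alpha^j$.
Hence the embeddings are compatible with $s_\alpha$, and therefore with $W_0$.
The equality $\mathsf H(\gamma)_{(\alpha)}=C_{(\alpha)}$ now holds for all roots.
A free $S$-module is the intersection of its localizations at height one primes, so $\mathsf H(\gamma)=C$.
\end{proof}

\subsection{Orbital integrals}\label{orbital}

Fix $s\in T(\F_q)$, with stabilizer $W_s\subset W_0$.
Let $\cU\subset G$ be the variety of elements whose semisimple part is geometrically conjugate to $s$.
By a {\it pair} we mean $(J,e)$ with $e\in\overline P_J(\F_q)\cap\cU(F)$.
We use the following parametrization of Barbasch--Moy \cite{BM} and DeBacker \cite[\S5]{DeB}.

\begin{prop}\label{bm}
\begin{enumerate}[(i)]
\item An element of $\cU(F)\cap eP_J^+$ is either $P_J^+$-conjugate to $e$, or has a conjugacy class of larger dimension than that of $e$.
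\item Every $G(F)$-class in $\cU(F)$ contains the element $e$ of some pair.
Two pairs in the same class are joined by a chain of conjugations in $\overline P_J(\F_q)$ and of moves $(J,e)\leftrightarrow(J',e)$ with $J\subset J'$.
\end{enumerate}
\end{prop}

These references treat $s=1$, for arbitrary reductive groups.
For general $s$, the semisimple part of an element of $\cU(F)\cap eP_J^+$ has order prime to $q$, so it is $P_J^+$-conjugate to that of $e$.
One then applies the case $s=1$ to its centralizer, whose building is its fixed point set in the building of $G$.

Let $A$ be a finite-dimensional representation of $\Lambda\rtimes W_s$, and put
$$
E=\Ind_{\Lambda\rtimes W_s}^{\tW}A=\bigoplus_{s'\in W_0s}E_{s'}.
$$
For $v\in W_J$, let $R_v$ be Deligne--Lusztig induction \cite{DL} to $\overline P_J(\F_q)$ from the torus $T_v(\F_q)=T(k)^{v\sigma}$.
Let $\phi_v$ be the function on this torus equal to $\tr(v,E_{s'})$ at each $v$-fixed $s'\in W_0s$, and to $0$ elsewhere.
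Put
$$
Q^J_{s,A}=\frac1{\sharp W_J}\sum_{v\in W_J}R_v(\phi_v).
$$
For $s=1$, this is $Q^J_E$.

\begin{theo}\label{formula}
There is a unique linear combination $D=D_{s,A}$ of the orbital integrals over the classes in $\cU(F)$ such that
$$
D(1_{eP_J^+})=q^r\vol(P_J^+)\,Q^J_{s,A}(e)
$$
for all pairs $(J,e)$.
It satisfies $D(f_\mu)=h_{E,\mu}(q^{-1})$.
\end{theo}

\begin{proof}
Choose one pair in each class.
By Proposition \ref{bm}(i), the orbital integrals of the chosen functions $1_{eP_J^+}$ form an invertible triangular matrix.
So a unique $D$ has the required values at the chosen pairs.

For an arbitrary pair, let $\psi_J(e)$ be the difference of the two sides.
For $J\subset J'$, the Mackey formula gives
$$
\psi_J(e)=\sum_{n\in P_J^+/P_{J'}^+}\psi_{J'}(en).
$$
Suppose that $\psi$ vanishes on all classes of larger dimension than that of $e$.
By Proposition \ref{bm}(i), the right side is then a positive multiple of $\psi_{J'}(e)$.
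By Proposition \ref{bm}(ii) and descending induction, $\psi=0$.
This proves the first assertion.

Next we rewrite $D$ on the Iwahori--Hecke algebra.
For each $w\in W_0$, choose a regular $\gamma_w\in T(k)^{w\sigma}$.
If $\tw=\vp^\lambda w$ has finite order, then Lang's theorem in a parahoric subgroup conjugates $\tw\sigma$ to $\sigma$.
This takes $\gamma_w$ to a compact regular semisimple element of $G(F)$.
Let $O_{\tw}$ be its orbital integral, with volume $1$ on the maximal compact subgroup of the centralizer.
We claim that on $I$-biinvariant functions
\begin{equation}\label{expansion}
D=\frac1{\sharp W_0}\sum_{\tw}\frac{\tr(\tw,E)}{\det(1-q^{-1}w)}\,O_{\tw},
\end{equation}
where $\tw$ runs over the elements of finite order modulo conjugation by $\Lambda$.

Both sides are invariant and supported on compact elements.
The cocenter is spanned by the functions $1_{IyI}$ for minimal length representatives $y$ of the conjugacy classes of $\tW$ \cite{HN}.
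If $y$ has infinite order, then $IyI$ has no compact elements \cite{He18}.
Otherwise we may take $y$ in some $W_J$.
So it suffices to check \eqref{expansion} on a unipotent character $\chi$ of $\overline P_J(\F_q)$, inflated to $P_J$.

Put $c_v=\langle\chi,R_v(1)\rangle$.
The Deligne--Lusztig restriction of $\chi$ to $T_v(\F_q)$ is the constant $c_v$, and $\sharp T_v(\F_q)=q^r\det(1-q^{-1}v)$.
Hence
$$
D(\chi)=\frac{\vol P_J}{\sharp W_J}\sum_{v\in W_J}\frac{\tr(v,E)}{\det(1-q^{-1}v)}\,c_v .
$$
The value of $\chi$ at a regular element of $T_v(\F_q)$ is also $c_v$, and the fixed points of $\gamma_w$ in the partial affine flag variety are $\tW/W_J$.
Hence
$$
O_{\tw}(\chi)=\vol P_J\sum_{y\in\Lambda^w\backslash(\tW/W_J)^{\tw}}c_{y^{-1}\tw y}.
$$
Since $\Lambda$ acts freely on $\tW/W_J$ with $\sharp W_0/\sharp W_J$ orbits, \eqref{expansion} follows.

It remains to evaluate the right side of \eqref{expansion} at $f_\mu$.
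It is additive in $E$, so we may assume that $E$ is irreducible.
We choose $\ell$ and $\overline{\mathbb Q}_\ell\cong\C$ so that the eigenvalues of $\Lambda$ on $E$ are $\ell$-adic units.
Fix $w$ and take $\gamma=\gamma_w$.
Then $\Lambda\backslash Y$ is proper, and $E$ defines a local system on it.
As in \cite[\S15]{GKM}, the trace formula for $w\sigma$ gives
$$
\sum_{\tw\in\Lambda w}\tr(\tw,E)\,O_{\tw}(f_\mu)
=\tr\bigl(w\sigma,R\Gamma(\Lambda\backslash Y,\cF_\gamma\otimes E)\bigr),
$$
with $\tw$ as in \eqref{expansion}.
Here we use that $\tr(\tw,E)=\tr(\tw^{-1},E)$, as $\tw$ lies in a finite Weyl group.
By Proposition \ref{homology}, the right side is
$$
\sum_iq^{-i}\tr\bigl(w,R\Hom_\Lambda((C\otimes_S\C)_i,E)\bigr)
=\det(1-q^{-1}w)\sum_iq^{-i}\tr\bigl(w,\Hom_\Lambda(C_i,E)\bigr).
$$
The equality holds because $C$ is free over $S$ and each $C_i$ is projective over $\C[\Lambda]$.
Averaging over $w$ and applying Proposition \ref{hodge}(i), we obtain $h_{E,\mu}(q^{-1})$.
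\end{proof}

\section{Proof of Theorem \ref{intro-main}}

Let $X$ be the class of $su\in G(\C)$, where $s\in T(\C)$ and $u$ is unipotent in $H=Z_G(s)$.
The group $H$ is connected, with Weyl group $W_s$.
Put $d=\dim X$ and $b=N-d/2$.

\subsection{Components of critical dimension}\label{critical}

Let $\omega$ be an invariant volume form on $X$.
Choose a smooth projective compactification of $X$ whose boundary $\bigcup_j\partial_j$ is a simple normal crossings divisor.
We require that for every fundamental representation $\pi_i$ of $G$, the map $g\mapsto[\pi_i(g):1]$ extends to a morphism to projective space.

A point $g\in X(L)$ extends to an arc in the compactification, with contact orders $m_j\ge0$ along the $\partial_j$.
A {\it piece} of $X(L)$ is the set of arcs with given $(m_j)$ and with origin in a given connected component $Z$ of the corresponding stratum.
It is an irreducible cylinder.
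As in motivic integration, its {\it dimension} with respect to $\omega$ is $-\sum_jm_ja_j$, where $a_j=1+\operatorname{ord}_{\partial_j}\omega$.

The double coset of $g$ is determined by the pole orders of the $\pi_i(g)$, and these are linear in $(m_j)$.
So there are dominant $\mu_j\in\Lambda$ such that $X_\mu$ is the disjoint union of the pieces with $\sum_jm_j\mu_j=\mu$.
We define $\dim X_\mu$ as the largest dimension of these pieces, and $n_X(\mu)$ as the number of those of dimension $\langle\mu,\rho\rangle$.

We spread out these data over a finitely generated ring, together with the same data for the other classes with semisimple part $s$.
We then specialize to a finite field $\F_{q_0}$ of large characteristic.
From now on, $q$ runs over the powers of $q_0$, which we may enlarge, and implied constants do not depend on $q$.
Let $O_X$ be integration over $X(F)$ against $|\omega|$.
For a $G(F)$-class $o\subset\cU(F)$, define $O_o$ in the same way.

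\begin{lemm}\label{limit}
We have $\dim X_\mu\le\langle\mu,\rho\rangle$ and $n_X(0)=1$.
The number $n_X(\mu)$ is finite, and
$$
\lim_{q\to\infty}O_X(f_\mu)=n_X(\mu).
$$
In particular, it does not depend on the compactification.
\end{lemm}

\begin{proof}
Over a local field of good reduction, the volume of a piece is
\begin{equation}\label{piece}
\sharp Z(\F_q)\,(q-1)^{d-\dim Z}\,q^{-d-\sum_jm_ja_j}.
\end{equation}
Embed our ring in the integers of a $p$-adic field of characteristic zero, over whose residue field every $Z$ has a point.
Orbital integrals over this field are tempered \cite{Clo}.
Thus the volume of $X\cap K\vp^\mu K$ is at most $q^{\langle\mu,\rho\rangle}$ times a polynomial in $\mu$.
Applying \eqref{piece} with a single $m_j$ tending to infinity, we get $-a_j\le\langle\mu_j,\rho\rangle$.
If $\mu_j=0$, the finiteness of the volume of $X\cap K$ gives $a_j>0$.

This proves the first assertions.
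It also shows that the number of pieces of $X_\mu$ of dimension $-n$ is finite and grows polynomially in $n$.
By \eqref{piece} and the Lang--Weil estimate, $q^{-\langle\mu,\rho\rangle}O_X(1_{K\vp^\mu K})$ tends to $n_X(\mu)$.
Finally,
$$
f_\mu=\sum_{\lambda\le\mu}q^{-\langle\lambda,\rho\rangle}m_\mu^\lambda(q^{-1})\,1_{K\vp^\lambda K},
$$
where $m_\mu^\mu=1$ and the other polynomials $m_\mu^\lambda$ have no constant term \cite{Lus83}.
\end{proof}

For a pair $(J,e)$, let $d_e$ be the dimension of the class of $e$ in $\overline P_J$.
Estimates of the following kind are used by Tsai \cite{Tsa}.

\begin{lemm}\label{volume}
For all pairs, $O_X(1_{eP_J^+})=O(q^{-(d+d_e)/2})$.
If $e\in X(F)$, then $O_X(1_{eP_J^+})=q^{-(d+d_e)/2}$.
\end{lemm}

\begin{proof}
Suppose that $e\in X(F)$.
By Proposition \ref{bm}(i), we need the volume of the $P_J^+$-orbit of $e$.
This is the volume of the image of $\operatorname{Lie}P_J^+$ in $\fg/\fg^e$.
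Let $x$ be a rational point in the facet of $J$.
Over a tame extension, conjugation by $\vp^x$ makes $e$ constant.
The lattice then has a basis $\vp^{c_i}v_i$ with $v_i$ constant and $0<c_i\le1$.
Exactly $d_e$ of the $c_i$ equal $1$.
The others are symmetric about $1/2$, since $\fg/\fg^e$ is a self-dual representation of the centralizer.
So $\sum_ic_i=(d+d_e)/2$.

We turn to the bound.
The pieces of $X(F)\cap P_J$ of dimension less than $-d$ have total volume $O(q^{-d})$, and the same holds with $2N$ in place of $d$.
On the finitely many pieces of dimension at least $-2N$, membership in $eP_J^+$ is a constructible condition on $e$ and on a jet of bounded order.
By the Lang--Weil estimate, the bound is therefore a statement about the dimensions of the fibers of a constructible family.
So we may fix $e$ and take $q$ to be a sufficiently divisible power of $q_0$.

After conjugation, and after replacing $s$ by a $W_0$-conjugate, we have $e=se'$ with $e'\in H$ unipotent.
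The set $X(F)\cap eP_J^+$ fibers over the $P_J^+$-orbit of $s$, whose volume was computed above.
Its fiber is the analogous set for $H$.
It therefore suffices to treat unipotent $X$ and $e$ in a split reductive group.
The Springer fiber of $e$ in $\overline P_J$ has codimension $d_e/2$ in the flag variety.
For our $q$, it follows that at least a constant times $q^{d_e/2}$ conjugates of $e$ lie in $I^+/P_J^+$.
We are reduced to proving that $O_X(1_{I^+})=O(q^{-d/2})$.

Let $\fg=\bigoplus_i\fg_i$ be the dominant Jacobson--Morozov grading of $X$, and let $\Phi_i$ be the set of roots in $\fg_i$.
Then $d=2\sharp\Phi_{\ge2}+\sharp\Phi_1$.
By Ranga Rao's formula \cite{Rao}, up to a factor tending to $1$,
$$
O_X(f)=\int_K\int_{\fg_{\ge2}(F)}f(g\exp(y)g^{-1})\,|\Pf(y_2)|\,dy\,dg,
$$
where $\Pf(y_2)$ is the Pfaffian of $\langle y_2,[\cdot,\cdot]\rangle$ on $\fg_{-1}$.
Take $f=1_{I^+}$, and consider $g\in IwB(\F_q[[\vp]])$ with $w\in W_0$.
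Let $n_i^\pm$ be the number of $\alpha\in\Phi_i$ with $\pm w\alpha>0$.
These $g$ have volume at most $q^{-n^+_{\ge1}}$, and $y$ runs over a lattice of volume $q^{-n^-_{\ge2}}$.
Modulo $\vp$, the root spaces for $-\alpha$ with $\alpha\in\Phi_1$ and $w\alpha<0$ span an isotropic subspace.
So $\Pf(y_2)$ has valuation at least $n_1^--\frac12\sharp\Phi_1$.
The product of the three bounds is $q^{-d/2}$.
\end{proof}

\subsection{The dual of a conjugacy class}\label{construction}

We work over $\C$ and identify $\fh=\operatorname{Lie}H$ with its dual.
Let $\OO\subset\fh$ be the orbit of $\log u$.
By \cite[Theorem A]{Pre}, there is a primitive ideal $\cI\subset U(\fh)$ such that, for $\cA=U(\fh)/\cI$, the scheme $\operatorname{Spec}\gr\cA$ has support $\overline\OO$ and is reduced along $\OO$.
Fix any such $\cI$.
Let $\lambda\in\ft^*$ be its infinitesimal character, and put $\kappa=\exp(-2\pi i\lambda)\in\hT$.
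We let $U(\fh)$ act on $H$ by left invariant operators, and we put
$$
\cM=\cD_H/(\cD_H\cI+\cD_H\ad\fh),\qquad
\Delta(x)=\prod_{\alpha\in\Phi^+(H,T)}\sin\pi\alpha(x).
$$

Let $A$ be the space of functions $x\mapsto\Delta(x)f(\exp2\pi ix)$ on $\ft$, where $f$ is a local holomorphic solution of $\cM$ on the regular semisimple locus.
By Harish-Chandra's formula for radial parts, these functions are exponential polynomials with exponents in $2\pi iW_s\lambda$.
In particular they are entire, and $A$ is a finite-dimensional representation of $\Lambda\rtimes W_s$.
We define
$$
E_X=\Ind_{\Lambda\rtimes W_s}^{\tW}A .
$$
Let $\hX$ be the union of the classes $\hX_E$, and $\cL$ the sum of the $\cL_E$, over the composition factors $E$ of $E_X$ with $\dim\hX_E=d$, counted with multiplicity.
All these classes have semisimple part $\kappa$.

For $x\in\Lambda\otimes\mathbb Q$, put $Z=Z_H(\exp2\pi ix)$ and $\fz=\operatorname{Lie}Z$.
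The stabilizer of $x$ in $\Lambda\rtimes W_s$ is the Weyl group $W_x^\circ\rtimes\pi_0(Z)$ of $Z$, where $\pi_0(Z)$ preserves a chamber.
Let $\mathrm{Spr}$ be the Springer complex on the nilpotent cone of $\fz$, and put
$$
\cS_x=(\mathrm{Spr}\otimes A)^{W_x^\circ}.
$$
It is $Z$-equivariant, with $Z$ acting on $A$ through $\pi_0(Z)$.

\begin{prop}\label{restriction}
The complex $\cS_x$ is supported on $\overline\OO\cap\fz$.
At $e\in\OO\cap\fz$, its stalk is the trivial one-dimensional representation of the stabilizer $Z^e$, placed in the top degree of the Springer fiber.
\end{prop}

\begin{proof}
We first compute $\gr\cM$ over $H\times\OO\subset T^*H$, for the order filtration.
Put $\mathcal B=\cD_H/\cD_H\cI$.
Since $\cI$ is $\Ad$-invariant, right multiplication by left and right invariant operators makes $\mathcal B$ a module over $\cA^e=\cA\otimes\cA^{\mathrm{op}}$.
We have $\cM=\mathcal B\otimes_{\cA^e}\cA$ and $\gr\mathcal B=\mathcal O_H\otimes\gr\cA$.
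In particular, the characteristic variety of $\cM$ lies in $H\times\overline\OO$.

A filtered free resolution of $\cA$ over $\cA^e$ gives a spectral sequence that starts from $\operatorname{Tor}^{\gr\cA^e}_*(\gr\mathcal B,\gr\cA)$ and has limit $\gr\cM$ in degree $0$.
The map $H\times\OO\to\OO\times\OO$, $(h,e)\mapsto(e,\Ad(h)e)$, is smooth.
So the higher Tor sheaves vanish over $H\times\OO$.
Over this set, $\gr\cM$ is therefore the structure sheaf of the smooth variety $\{(h,e)\mid\Ad(h)e=e\}$.

Let $\cM_x$ be the pullback of $\cM$ to a neighborhood of $0\in\fz$ along $y\mapsto\exp(2\pi ix)\exp(y)$.
This map is transversal to the conjugacy classes, hence noncharacteristic.
So $\gr\cM_x$ is supported over $\overline\OO\cap\fz$.
Over $\OO\cap\fz$, it is $Z$-equivariantly the structure sheaf of
$$
\Sigma=\{(y,e)\mid e\in\OO\cap\fz,\ [y,e]=0\}.
$$

We now describe $\cM_x$ in a second way.
After a finite cover of $H$, the module $\cM$ is a quotient of the parabolic induction of a local system on the torus \cite[\S1]{Gin22}.
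Since the Grothendieck--Springer map is small, the composition factors of $\cM$ are minimal extensions from the regular semisimple locus.
On that locus, the solutions of $\cM_x$ form the representation $A\otimes\varepsilon$, where $\varepsilon$ is the character by which $\Delta$ transforms.
This character is the sign on $W_x^\circ$.
It is trivial on $\pi_0(Z)$, because $\Delta$ has constant sign on a real chamber near $x$.
The Fourier transform takes $\mathrm{Spr}$ to the Grothendieck--Springer complex and twists the Weyl group action by the sign \cite{HK}.
This isomorphism is natural for automorphisms of $\fz$.
Hence $\cM_x$ has the same equivariant composition factors as the Fourier transform of the $\cD$-module with solution complex $\cS_x$, suitably shifted.

Let $\xi$ be an equivariant local system on a nilpotent orbit $Ze$, and consider the Fourier transform of its minimal extension.
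Since this extension is homogeneous, the transform has a good filtration with the same associated graded \cite{HK}.
This sheaf is supported over $\overline{Ze}$.
Over $Ze$, it is the pullback to the conormal bundle of $\xi$ tensored with the canonical bundle of $Ze$.
The latter is equivariantly trivial, as $Ze$ is symplectic.

The assertion about the support follows.
Moreover, each $Z$-orbit in $\OO\cap\fz$ is open in $\overline\OO\cap\fz$.
After completing along $y=0$, the class of the associated graded in the equivariant Grothendieck group of $\Sigma$ is additive and independent of the good filtration.
Restrict this class to $(0,e)$.
The first description gives the trivial representation of $Z^e$.
The second gives the dual of the sum of the local systems on $Ze$ that occur in $\cS_x$.
This proves the assertion about the stalk.
\end{proof}

\begin{theo}\label{main}
For every dominant $\mu$, we have $\dim X_\mu\le\langle\mu,\rho\rangle$ and
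$$
n_X(\mu)=\dim\Hom_{\hG}\bigl(V_\mu,\Gamma(\hX,\cL)\bigr).
$$
If $X$ is semisimple, we have moreover the exact formula
$$
O_X(f_\mu)=\sharp G(\F_q)\,q^{b-\dim G}\,h_{E_X,\mu}(q^{-1}).
$$
\end{theo}

\begin{proof}
Let $D=D_{s,A}$ be the distribution of Theorem \ref{formula}.
Let $N_J$ be the number of positive roots of $\overline P_J$, and put $\zeta=q^{\dim G}/\sharp G(\F_q)$.
Then $\zeta\to1$, and $q^r\vol(P_J^+)=\zeta q^{-N-N_J}$.

Let $(J,e)$ be a pair.
The centralizer in $\overline P_J$ of the semisimple part of $e$ is a form of one of the groups $Z$ above, with $x$ in a $W_0$-translate of the facet of $J$.
Apply the character formula of \cite{DL}, and write Green functions as traces on Springer fibers \cite{Kaz}.
We find that $Q^J_{s,A}(e)$ is the trace of Frobenius on the stalk of $\cS_x$ at the logarithm of the unipotent part of $e$.
Only finitely many $x$ are needed, so Proposition \ref{restriction} remains true after our specialization.
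The Springer fiber in question has dimension $N_J-d_e/2$.
Hence $Q^J_{s,A}(e)$ is $O(q^{N_J-d_e/2})$, it vanishes unless $e\in\overline X(F)$, and it equals $q^{N_J-d_e/2}$ if $e\in X(F)$.
The last value is the same for all rational forms because $Z^e$ acts trivially on the stalk.

For each class $o\subset\cU(F)$, choose a pair $(J,e)$ in $o$, and put
$$
\varphi_o=q^{N+d_e/2}\,1_{eP_J^+},\qquad O'_o=q^{-N+\frac12\dim o}\,O_o .
$$
The number of classes is bounded.
By Proposition \ref{bm}(i) and Lemma \ref{volume}, the matrix $O'_{o'}(\varphi_o)$ has bounded entries and diagonal entries $1$, and its other entries vanish unless $\dim o'>\dim o$.
So its inverse is bounded.
By the previous paragraph, the numbers $\zeta^{-1}D(\varphi_o)$ are bounded.
They equal $1$ for $o\subset X(F)$, and they vanish for all other $o$ of dimension at least $d$.
Since conjugacy classes have even dimension, we obtain
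\begin{equation}\label{approx}
\zeta^{-1}q^bD=O_X+\sum_{\dim o<d}c_o\,O_o,\qquad c_o=O(q^{-1}).
\end{equation}
If $X$ is semisimple, the sum is empty, and Theorem \ref{formula} gives the exact formula.

In general, $f_\mu\ge0$, so each $O_o(f_\mu)$ is bounded by Lemma \ref{limit} for the geometric class of $o$.
Thus \eqref{approx}, Lemma \ref{limit} and Theorem \ref{formula} give
$$
n_X(\mu)=\lim_{q\to\infty}q^b\sum_E[E_X:E]\,h_{E,\mu}(q^{-1}).
$$
The series $h_{E,\mu}$ have nonnegative coefficients, and the limit is finite for every $\mu$.
Since $\Gamma(\hX_E,\cL_E)\ne0$, Proposition \ref{hodge}(ii) forces $b_E\ge b$ for every composition factor $E$.
By the same proposition, the factors with $b_E>b$ contribute nothing to the limit, and those with $b_E=b$ contribute the multiplicity of $V_\mu$ in $\Gamma(\hX,\cL)$.
\end{proof}

In many cases, the infinitesimal character alone determines the answer.

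\begin{coro}\label{cases}
\begin{enumerate}[(i)]
\item If $Z_{\hG}(\kappa)$ is connected and has codimension $\dim X$ in $\hG$, then $n_X(\mu)=\dim V_\mu^{Z_{\hG}(\kappa)}$.
\item Suppose that $G$ is simply laced, $X$ is unipotent and $\lambda$ is integral.
Identify the Lie algebras of $G$ and $\hG$.
Then $n_X(\mu)$ is the multiplicity of $V_\mu$ in $\C[\OO]$.
\end{enumerate}
\end{coro}

\begin{proof}
In (i), the class of $\kappa$ is the only class of dimension $d$ with semisimple part $\kappa$.
Its equivariant local systems are constant, and $\cL$ has rank one because $n_X(0)=1$.

In (ii), we have $\kappa=1$, so the composition factors of $E_X=A$ are representations of $W_0$.
The Springer correspondences of $G$ and $\hG$ agree.
By Proposition \ref{restriction} with $x=0$, the pair $(\hX,\cL)$ is $\exp\OO$ with the constant local system of rank one.
\end{proof}

\begin{rema}\label{examples}
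If $u=1$ and $H$ is a Levi subgroup, take $\cI$ to be the kernel of a generic character of $\fh$.
Then Corollary \ref{cases}(i) gives $n_X(\mu)=\dim V_\mu^{\widehat H}$.
For $H=T$, this is $\dim V_\mu(0)$.

For rigid unipotent classes of exceptional groups, the values of $\lambda$ are listed in \cite{Pre} and \cite{LMM}.
Corollary \ref{cases}(i) gives, for example, the following dual classes.
$$
\begin{array}{c|ccccc}
G&G_2&G_2&F_4&F_4&E_8\\
X&A_1&\tilde A_1&A_1&\tilde A_2+A_1&4A_1\\
\dim X&6&8&16&36&128\\
\text{type of }Z_{\hG}(\kappa)&A_2&A_1\times A_1&B_4&A_2\times A_2&D_8
\end{array}
$$
Corollary \ref{cases}(ii) applies to the minimal unipotent classes in types $D$ and $E$.
For $X=G_2/\mathrm{SL}_3$, we have $\kappa=1$, and $E_X$ is induced from the sign character of $W_s$.
Its factors are the Springer representations of the identity and of the minimal unipotent class of $\hG$, so $\hX$ is the latter class.

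For minimal unipotent classes, these answers can be checked directly.
Let $\theta$ be the highest root of $G$.
Ranga Rao's formula shows that $n_X(\mu)=1$ if $\mu\in\Z_{\ge0}\theta^\vee$, and that $n_X(\mu)=0$ otherwise.
These are the highest weights in the rings of functions on $G_2/\mathrm{SL}_3$, on $F_4/\mathrm{Spin}_9$, and on the minimal nilpotent orbits in types $D$ and $E$.
\end{rema}

\end{document}
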